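\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Rm}{Rm}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{step}{Step}

\begin{document}

\title[The Yang--Mills--Higgs flow in dimension four]{Long-time existence and curvature bounds for the Yang--Mills--Higgs flow in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

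\begin{abstract}
On a closed Riemannian four-manifold, we study the gradient flow of the Yang--Mills--Higgs functional, for an arbitrary compact group and an arbitrary orthogonal representation. We prove that no singularity forms in finite time as long as the Higgs field stays bounded. In particular, for the usual quartic potential, every smooth initial datum produces a smooth solution for all time. In the absence of a Higgs field, this is a theorem of Waldron. We also bound the curvature by an iterated exponential of the time and the initial curvature, where the number of iterations is controlled by the energy and the size of the Higgs field. This bound appears to be new for the Yang--Mills flow itself.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension four. Let $P\to M$ be a principal bundle with compact structure group $G$, whose Lie algebra carries an invariant inner product. Let $P_0\to M$ be a second principal bundle, with compact group $G_0$ and a fixed connection, and let $E$ be the vector bundle associated with $P\times_MP_0$ by an orthogonal representation of $G\times G_0$. The group $G_0$ may be trivial; its purpose is to allow spinor-valued or tensor-valued fields. Finally, let $W:E\to\R$ be a smooth function, invariant under the gauge transformations of $P$. For a connection $A$ on $P$ and a section $\phi$ of $E$, the Yang--Mills--Higgs energy is
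$$\cE(A,\phi):=\int_M\Big(\frac12|F_A|^2+\frac12|D_A\phi|^2+W(\phi)\Big)dv_g.$$
We study its gradient flow
\begin{equation}\label{Flow}
\partial_tA=-D_A^*F_A-J,\qquad\partial_t\phi=-D_A^*D_A\phi-W'(\phi),
\end{equation}
where $W'$ is the fibrewise gradient of $W$ and the current $J$ is defined by $\ip{J}{\alpha}=\ip{D_A\phi}{\alpha\cdot\phi}$ for all $1$-forms $\alpha$ with values in the adjoint bundle. When $E$ has rank zero, \eqref{Flow} is the Yang--Mills flow. Dimension four is critical for these flows, and the question we address is whether the curvature can concentrate in finite time.

\smallskip
The Yang--Mills flow is globally smooth in dimensions two and three (R\aa de \cite{R1}), while it may blow up in dimensions five and higher (Naito \cite{N}). In dimension four, Struwe \cite{St} and Schlatter \cite{Sc} constructed weak solutions with finitely many singular points. Schlatter, Struwe and Tahvildar-Zadeh \cite{SST} excluded such points for equivariant solutions, and Waldron \cite{W} excluded them in general. Concentration in infinite time does occur: Sire, Wei and Zheng \cite{SWZ} gave examples on $\R^4$, including towers of bubbles.

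\smallskip
Less is known in the presence of a Higgs field. Global existence was obtained by Hassell \cite{Ha} on $\R^3$, by Hong \cite{Ho} for holomorphic data on K\"ahler manifolds, and by Hong and Schabrun \cite{HS} for the abelian Seiberg--Witten flow. On a general closed four-manifold, Fang and Hong \cite{FH} extended Struwe's theory and showed that at most finitely many singular points appear at the maximal time. To our knowledge, it has remained open whether such points exist. We show that they do not.

\subsection{A long-time existence result}

Our first result is as follows.

\begin{theorem}\label{Th1}
Assume that there is a constant $C_W$ such that
\begin{equation}\label{HypW}
\ip{W'(\phi)}{\phi}\ge-C_W\big(1+|\phi|^2\big)\quad\forall\phi\in E.
\end{equation}
Then for every smooth pair $(A_0,\phi_0)$, the flow \eqref{Flow} has a smooth solution on $M\times[0,\infty)$ with initial datum $(A_0,\phi_0)$.
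\end{theorem}

No smallness, symmetry or complex structure is assumed. Condition \eqref{HypW} holds whenever $W$ is, on each fibre, a polynomial of degree two plus a nonnegative quartic form. This includes the potential $\gamma(|\phi|^2-1)^2$ with $\gamma\ge0$ and the potentials of nonabelian Seiberg--Witten type.

\subsection{An a priori bound on the curvature}

Theorem~\ref{Th1} is a consequence of an estimate that holds for every potential. Let $\exp_N$ be the $N$-fold iterate of the exponential function.

\begin{theorem}\label{Th2}
Given $m,\cE_0>0$, there is an integer $N$, depending only on $m$, $\cE_0$ and the fixed data $(M,g,P,P_0,E,W)$, with the following property. If $(A,\phi)$ is a smooth solution to \eqref{Flow} on $M\times[0,T)$, $T\le\infty$, with $|\phi|\le m$ and initial energy at most $\cE_0$, then
\begin{equation}\label{Tower}
\|F_{A(t)}\|_{L^\infty}\le\exp_N\big(t+\|F_{A(0)}\|_{L^\infty}\big)\quad\forall t\in[0,T).
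\end{equation}
If moreover $T<\infty$, then the solution extends smoothly beyond $T$.
\end{theorem}

We are not aware of an earlier explicit bound of this kind for arbitrary data, even without a Higgs field. The iterated exponentials come from towers of bubbles, in which each level sets the time scale of the next one. We do not claim that our value of $N$ is optimal.

\smallskip
The proof adapts an idea of Premoselli and V\'etois \cite{PV} (see also Devillanova and Solimini \cite{DS}). For sign-changing solutions of a critical elliptic equation in dimension $n$, they apply a Pohozaev identity around the least concentrated bubble, of scale $\mu$, on a ball of radius comparable to $\sqrt\mu$. The interior term has size $\mu^2$, and its sign does not depend on the shape of the bubbles. The boundary term is $O(\mu^{(n-2)/2})$, so it is negligible when $n\ge7$. No classification of bubbles is needed.

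In our setting, the interior term is the time derivative of the second moment of $|F_A|^2$, which again has size $\mu^2$. The curvature of a bubble decays like $|x|^{-4}$, which corresponds to the borderline dimension $n=6$ in \cite{PV}. We therefore let the radius of the ball depend on time and enlarge it by a logarithmic factor. The outcome is that shrinking the outermost scale $\mu$ by a large fixed factor costs at least $c/\log(1/\mu)$, in time or in dissipated energy. These costs are not summable. An induction on the concentrated energy then reaches the inner bubbles.

Two further ingredients come from Waldron's proof \cite{W}: the weighted energy identity built on the stress-energy tensor, and the use of sharp decay rates for $F_A$ and $D_A^*F_A$ in neck regions. Since the estimates of \cite{W} concern the flow without current, we prove the ones we need by a separate argument. The refined Kato inequality used for this purpose goes back, in the stationary case, to R\aa de \cite{R2}.

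\subsection{Organization of the article}
In Section~\ref{Sec2}, we state two corollaries and the almost conservation law on which our results rest. This law is established in Section~\ref{Sec3}. The theorems and the corollaries are deduced from it in Section~\ref{Sec4}.

\section{Additional results}\label{Sec2}

\subsection{Two special cases}

For the usual potentials, the bound on the Higgs field in Theorem~\ref{Th2} is automatic.

\begin{corollary}\label{Cor1}
Assume that $\ip{W'(\phi)}{\phi}\ge0$ whenever $|\phi|$ is large. Then every smooth initial datum produces a global smooth solution satisfying \eqref{Tower} for all $t\ge0$, where $N$ depends on the initial datum only through upper bounds on $\cE(A_0,\phi_0)$ and $\|\phi_0\|_{L^\infty}$. In particular, for the Yang--Mills flow, $N$ depends only on $(M,g,P)$ and the initial energy.
\end{corollary}

We also obtain global solutions of the Yang--Mills flow in every higher dimension.

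\begin{corollary}\label{Cor2}
Let $k\ge1$ and $\mathbb T^k:=\R^k/\mathbb Z^k$. On the pull-back of $P$ to $M\times\mathbb T^k$, the Yang--Mills flow starting from any smooth $\mathbb T^k$-invariant connection has a smooth solution for all time.
\end{corollary}

\subsection{An almost conservation law}

From now on, $(A,\phi)$ is a solution as in Theorem~\ref{Th2}, and we write $F=F_A$ and $D=D_A$. The letters $C$ and $c$ denote positive constants depending only on $m$, $\cE_0$ and the fixed data. For a time interval $I$, we set
$$\cD(I):=\int_I\int_M|\partial_tA|^2\quad\text{and}\quad\delta(I):=|I|+\cD(I).$$
Given $x_0\in M$, we let $r:=d_g(x_0,\cdot)$ and
$$B_\sigma:=\{r<\sigma\},\qquad\cA(\sigma):=\{\sigma\le r\le2\sigma\},\qquad f(\sigma,t):=\int_{\cA(\sigma)}|F(t)|^2.$$
A small constant $\eps>0$ will be fixed in Section~\ref{Sec3}. We say that $[\mu,R]$ is a \emph{neck} at time $t$ if $f(\sigma,t)\le4\eps$ for all $\sigma\in[\mu,R]$. We fix a smooth function $\zeta:[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$.

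\begin{proposition}\label{Pr}
There are constants $\eps,r_0,c_0,C>0$ with the following property. Let $R\le r_0$, $0<\mu\le\exp(-R^{-10})$, $L:=\log(1/\mu)$ and $4\le K\le L$. Assume that $[\mu,R]$ is a neck at every time in $I_0=[t_0,t_1]\subset[0,T)$ and that $L\,\delta(I_0)\le c_0$. Then the quantity
\begin{equation}\label{DefQ}
Q(t):=\int_Mr^2\zeta\Big(\frac{r}{\sqrt K\mu}\Big)|F(t)|^2
\end{equation}
satisfies
$$|Q(t_1)-Q(t_0)|\le C\mu^2\big(K^{-1/4}+KL\,\delta(I_0)\big).$$
\end{proposition}

Nothing is assumed on the structure of the solution inside $B_\mu$. The radius $r_0$ is much smaller than the injectivity radius. We will decrease it finitely many times, which does not affect the other constants.

\section{Proof of Proposition~\ref{Pr}}\label{Sec3}

We first collect the basic identities. We write $\Delta:=-\nabla^*\nabla$ and
$$a:=\partial_tA,\qquad b:=D^*F,$$
so that $a=-b-J$, $D^*b=0$ and $|J|\le C|D\phi|$. Since $\frac{d}{dt}\cE=-\|a\|_{L^2}^2-\|\partial_t\phi\|_{L^2}^2$ and $W(\phi)$ is bounded, we have
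\begin{equation}\label{Energy}
\int_M\big(|F|^2+|D\phi|^2\big)\le C,\quad\cD([0,T))\le C,\quad\int_I\int_M\big(|b|^2+|J|^2\big)\le C\delta(I).
\end{equation}
Testing the identity
\begin{equation}\label{EvPhi}
\tfrac12(\partial_t-\Delta)|\phi|^2=-|D\phi|^2-\ip{W'(\phi)}{\phi}
\end{equation}
against a cutoff function gives, for all $y\in M$ and $\sigma\le r_0$,
\begin{equation}\label{Morrey}
\int_I\int_{B(y,\sigma)}\big(|D\phi|^2+|J|^2\big)\le C\sigma^2\big(|I|+\sigma^2\big).
\end{equation}

Let $\#$ denote a bilinear contraction, and let $\cO$ denote any tensor that is a fixed smooth equivariant function of $(x,\phi)$. In particular, $\cO$ is bounded. Differentiating the definition of $J$ gives $DJ=\cO\#F+D\phi\#D\phi+\cO$. The Weitzenb\"ock formulas then yield
\begin{align}
(\partial_t-\Delta)F&=F\#F+\cO\#F+D\phi\#D\phi+\cO,\label{EvF}\\
(\partial_t-\Delta)D\phi&=(F+\cO)\#D\phi+\cO,\label{EvDPhi}\\
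(\partial_t-\Delta)b&=(F+\cO)\#b+(\cO\#F+\nabla D\phi+\cO)\#D\phi+\cO.\label{Evb}
\end{align}
In \eqref{EvDPhi}, the term $-b\cdot\phi$ coming from $\partial_tD\phi=D\partial_t\phi+a\cdot\phi$ cancels the same term in $\Delta D\phi$. In \eqref{Evb}, we used $\partial_tb=D^*Da+a\#F$ and $D^*b=0$, and the fact that $F$ is differentiated in $D^*DJ$ only through $D^*F$. By \eqref{EvPhi}--\eqref{EvDPhi}, if $C$ is large, the function $w:=|F|+C|\phi|^2+1$ satisfies, in the weak sense,
\begin{equation}\label{Sub}
(\partial_t-\Delta)w\le C'w^2\quad\text{and}\quad(\partial_t-\Delta)|D\phi|\le C(|F|+1)|D\phi|+C.
\end{equation}
In particular, the maximum principle gives
\begin{equation}\label{Short}
\|F(t)\|_{L^\infty}\le C\big(1+\|F(0)\|_{L^\infty}\big)\quad\text{for }t\le c\big(1+\|F(0)\|_{L^\infty}\big)^{-1}.
\end{equation}

With the convention $|F|^2=\sum_{i<j}|F_{ij}|^2$, the tensor $S_{ij}:=\ip{F_{ik}}{F_{jk}}-\frac12|F|^2g_{ij}$ is trace-free. The Bianchi identity gives the Pohozaev identity $\int\ip{\iota_XF}{b}=\int\ip{S}{\nabla X}$ for every vector field $X$. Since $\partial_tF=Da$, for every function $\chi(x,t)$ we obtain
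\begin{align}
\frac{d}{dt}\int_M\frac{\chi}{2}|F|^2&=\int_M\Big(\frac{\partial_t\chi}{2}|F|^2+\ip{\chi b-\iota_{\nabla\chi}F}{a}\Big)\label{Id1}\\
&=\int_M\Big(\frac{\partial_t\chi}{2}|F|^2+\ip{S}{\nabla^2\chi}-\chi\ip{b}{b+J}+\ip{\iota_{\nabla\chi}F}{J}\Big).\label{Id2}
\end{align}
If $\chi$ does not depend on time and $t,t'\in I$, then \eqref{Energy} and \eqref{Id1} give
\begin{equation}\label{Own}
\Big|\int_M\chi\big(|F(t)|^2-|F(t')|^2\big)\Big|\le C\|\chi\|_{L^\infty}\delta(I)+C\|\nabla\chi\|_{L^\infty}\sqrt{|I|\,\delta(I)}.
\end{equation}

The next lemma is the usual small-energy estimate (compare \cite{St,FH}).

\begin{lemma}\label{Lem1}
There is $\eps_0>0$ such that if $\sigma\le r_0$, $t\ge\sigma^2$ and $\int_{B(y,\sigma)}|F|^2\le\eps_0$ at all times in $[t-\sigma^2,t]$, then at the point $(y,t)$,
$$\sigma^4|F|^2\le\frac{C}{\sigma^2}\int_{t-\sigma^2}^t\int_{B(y,\sigma)}|F|^2+C\sigma^4\quad\text{and}\quad\sigma^{j+2}|\nabla^jF|+\sigma^j|\nabla^j\phi|\le C_j\quad\forall j\ge0.$$
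\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lem1}]
Let $\cP_\rho:=\overline B(y,\rho)\times[t-\rho^2,t]$. Choose $\rho\le\sigma$ maximizing $(\sigma-\rho)^2\max_{\cP_\rho}w$, and a point of $\cP_\rho$ where $w$ equals $k:=\max_{\cP_\rho}w$. Then $w\le4k$ in the backward cylinder of radius $(\sigma-\rho)/2$ at that point. If $(\sigma-\rho)^2k\ge4$, the mean value inequality for \eqref{Sub} in the cylinder of radius $k^{-1/2}$ gives $k^2\le Ck^2(\eps_0+\sigma^4)$. This is false when $\eps_0$ and $r_0$ are small. Hence $w\le C\sigma^{-2}$ in $\cP_{7\sigma/8}$.

Both inequalities in \eqref{Sub} are now linear, with potentials $O(\sigma^{-2})$. The mean value inequality gives the first estimate and, with \eqref{Morrey}, the bound $|D\phi|\le C/\sigma$ in $\cP_{\sigma/2}$. The higher derivatives are bounded by applying Bernstein's method inductively to \eqref{EvF} and \eqref{EvDPhi}.
\end{proof}

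We always take $4\eps\le\eps_0$. We next prove a decay estimate that is not sharp but holds at each fixed time.

\begin{lemma}\label{Lem2}
If $\eps$ and $r_0$ are small, $R\le r_0$ and $[\mu,R]$ is a neck at time $t$, then for all $\sigma\in[\mu,R]$,
$$f(\sigma,t)\le C\eps\Big(\Big(\frac\mu\sigma\Big)^{5/2}+\Big(\frac\sigma R\Big)^{5/2}\Big)+C\sigma^2\int_{B_{2R}}\min\Big(\frac r\sigma,\frac\sigma r\Big)^{1/2}|b|^2,$$
where $C$ does not depend on $\eps$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lem2}]
We may assume that $2\mu\le\sigma\le R/2$. We work with the metric $\tilde g:=r^{-2}g$, which is the metric of the cylinder $\R\times\Sp^3$ up to an error $O(r^2)$ in $C^2$. The $L^2$ norm of $2$-forms is conformally invariant, and the codifferential of $F$ for $\tilde g$ is $r^2b$. On the cylinder, the curvature term in the Weitzenb\"ock formula for $2$-forms is $2$. Thus, for every $2$-form $H$ with values in the adjoint bundle and supported in $\{\mu\le r\le2R\}$,
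$$\|DH\|^2+\|D^*H\|^2\ge\|\nabla H\|^2+(2-CR^2)\|H\|^2-C\int|F||H|^2\ge\frac{15}{8}\|H\|^2,$$
all norms being taken for $\tilde g$. Here we used H\"older's and Sobolev's inequalities on each dyadic annulus to bound $\int|F||H|^2$ by $C\sqrt\eps\,(\|\nabla H\|^2+\|H\|^2)$.

Take $H=\xi\varpi F$, where $\varpi:=\min(r/\sigma,\sigma/r)^{5/4}$ and $\xi$ is a cutoff function equal to $1$ on $\{2\mu\le r\le R\}$. Since $DF=0$ and $|\alpha\wedge F|^2+|\iota_\alpha F|^2=|\alpha|^2|F|^2$, the left-hand side is at most
$$\frac{11}{10}\cdot\frac{25}{16}\|H\|^2+C\eps\big(\varpi(\mu)^2+\varpi(R)^2\big)+C\int_{B_{2R}}\varpi^2r^2|b|^2\,dv_g.$$
The lemma follows because $\frac{11}{10}\cdot\frac{25}{16}<\frac{15}8$ and $\varpi^2r^2\le\sigma^2\min(r/\sigma,\sigma/r)^{1/2}$.
\end{proof}

The sharp estimates will come from the following barriers.

\begin{lemma}\label{Lem3}
Let $\kappa\ge1$, let $\Theta>0$ be continuous on a compact interval with $\int\Theta\le1/2$, and let $\psi$ be a combination of $e^{\kappa s}$ and $e^{-\kappa s}$ with positive coefficients. Then there is a $C^2$ function $\tilde\psi$ such that
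$$\psi\le\tilde\psi\le2\psi,\qquad|\tilde\psi'|\le\kappa\tilde\psi,\qquad\tilde\psi''=(\kappa^2-2\Theta)\tilde\psi.$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lem3}]
We solve $\tilde\psi(s)=\psi(s)+\kappa^{-1}\int e^{-\kappa|s-s'|}\Theta(s')\tilde\psi(s')\,ds'$ by a Neumann series. Since $\psi(s')\le e^{\kappa|s-s'|}\psi(s)$, the integral operator is positive and has norm at most $1/2$ for the norm $\sup|\cdot|/\psi$. The stated properties follow from the integral equation.
\end{proof}

\begin{lemma}\label{Lem4}
There is $c_1>0$ such that the following holds under the assumptions of Proposition~\ref{Pr}, if $\eps$, $c_0$ and $r_0$ are small. Let $I^*:=[t_*-6\ell,t_*]\subset I_0$, $I:=[t_*-\ell,t_*]$ and $\delta_*:=\delta(I^*)$. Then for $8\mu\le\sigma\le c_1\sqrt\ell/4$,
\begin{align}
\int_I\int_{\cA(\sigma)}r^2|b|^2&\le C\delta_*\Big(\mu^2+\frac{\sigma^4}{\ell}\Big),\label{Sharpb}\\
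\int_If(\sigma,t)\,dt&\le C\Big(\frac{\ell\mu^4}{\sigma^4}+\mu^2\delta_*+\frac{\sigma^4}{\ell}\Big(\delta_*+\Big(\frac{\mu^2}{\ell}\Big)^{5/4}\Big)\Big).\label{SharpF}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lem4}]
We translate time so that $I^*=[0,6\ell]$, and we observe that $\ell\le\delta_*\le c_0/L\le R^{10}$. We use the notation
$$s:=\log r,\qquad z:=\frac{r}{\sqrt\ell},\qquad\omega(r):=r^2\Big(\Big(\frac\mu r\Big)^{1/2}+z^{1/2}\Big),\qquad\Psi(r):=\delta_*\big(\mu^2+\ell z^{9/2}\big).$$
Since $r^3\mu\le r^{3/4}(\mu^2+r^{9/2})$ and $\ell\le\min(\delta_*,1)$, we have
\begin{equation}\label{Ratio}
\ell\omega^2+\delta_*\ell z^6\le Cz^{1/2}\Psi\quad\text{for }z\le1.
\end{equation}

\begin{step}\label{Step1}
There is a continuous function $V(r)>0$ on $[2\mu,\sqrt\ell]$ such that
\begin{equation}\label{V1}
r^2(|F|+1)\le V\ \text{ for }t\ge\ell,\qquad\sup V+\int V\,ds\le C\big(\sqrt\eps+\sqrt{c_0}\big),
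\end{equation}
and $V^2\le C((\mu/r)^{5/2}+\delta_*)$. Moreover, at every point $(y,t)$ with $4\mu\le r\le\sqrt\ell/2$ and $t\ge3\ell$, letting $\cP:=B(y,r/8)\times[t-r^2/64,t]$, we have
\begin{equation}\label{Smooth}
r^3|D\phi|+\sum_{j=0}^2r^{3+j}|\nabla^jb|\le C\Big(\iint_\cP|b|^2\Big)^{1/2}+C\omega\quad\text{and}\quad r^3|D\phi|\le C\omega.
\end{equation}
\end{step}

\noindent\emph{Proof of Step~\ref{Step1}.}
If $2\mu\le r(y)\le\sqrt\ell$ and $t\ge\ell$, then $B(y,r/4)\subset\cA(3r/4)$, so Lemma~\ref{Lem1} applies. It gives
\begin{equation}\label{Ders}
r^{j+2}|\nabla^jF|+r^j|\nabla^j\phi|\le C_j.
\end{equation}
Combining Lemma~\ref{Lem1} with Lemma~\ref{Lem2} and using $(r/R)^{5/2}\le r^2$, we obtain the first inequality in \eqref{V1} with
$$V(\sigma):=C\Big(\sqrt\eps\Big(\frac\mu\sigma\Big)^{5/4}+\sigma+d(\sigma)^{1/2}\Big),\qquad d(\sigma):=\int_0^{6\ell}\int_{B_{2R}}\min\Big(\frac r\sigma,\frac\sigma r\Big)^{1/2}|b|^2.$$
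We have $\sup d+\int d(\sigma)\,d\sigma/\sigma\le C\delta_*$, and $s$ ranges over an interval of length at most $L$. The Cauchy--Schwarz inequality and $L\delta_*\le c_0$ then give the remaining properties of $V$.

We now estimate the Higgs field. In $\{2\mu\le r\le\sqrt\ell\}\times[\ell,6\ell]$, the function
$$\Gamma:=\mu^{1/2}r^{-3/2}+r^{-1/2}(r^2+t-\ell)^{-1/4}$$
satisfies $(\partial_t-\Delta)\Gamma\ge(\frac12-Cr^2)r^{-2}\Gamma$. Indeed, $r^2\Delta=\partial_s^2+(2+O(r^2))\partial_s$ on radial functions. For each of the two terms, the logarithmic $s$-derivative is nonincreasing and lies in $[-\frac32,-\frac12]$, and the logarithmic $t$-derivative is at least $-\frac14r^{-2}$. On the parabolic boundary, $\Gamma\ge c/r$ and $|D\phi|\le C/r$. By \eqref{Sub}, \eqref{V1} and the comparison principle, $|D\phi|\le C\Gamma$. Hence $r^3|D\phi|\le C\omega$ for $t\ge2\ell$.

Finally, rescale $\cP$ to unit size and use a radial gauge for $A$ at the final time. By \eqref{Ders} and $\partial_tA=-b-J$, the connection coefficients and their spatial derivatives are bounded throughout the rescaled cylinder. Equations \eqref{EvDPhi} and \eqref{Evb} form a linear parabolic system for $(r^3b,r^3D\phi)$. Its coefficients are bounded and its source is $O(r^5)$, with all spatial derivatives. Since $r^5\le\omega$, the interior estimates give \eqref{Smooth}.

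\begin{step}\label{Step2}
For a small constant $c_1\le1/2$ and $4\mu\le r\le c_1\sqrt\ell$, we have, in normal coordinates,
\begin{equation}\label{Step2Eq}
\int_{4\ell}^{6\ell}\int_{\Sp^3}r^6|b(r\nu,t)|^2\,d\nu\,dt\le C\Psi(r).
\end{equation}
\end{step}

\noindent\emph{Proof of Step~\ref{Step2}.}
In this step, we use the Euclidean metric of the normal coordinates, and we denote by $\Delta_0$ and $\dv_0$ the corresponding operators coupled to $A$. Write $v:=r^3b=p\,\nu+q$, where $\nu=x/|x|$ and $q$ is tangent to $\Sp^3$. Set
$$\mathsf g:=r^5(\partial_t-\Delta_0)b,\qquad\mathsf e:=r^4\dv_0b,\qquad h:=\omega+r^2\Big(\iint_\cP|b|^2\Big)^{1/2}.$$
The metric $g$ is Euclidean up to $O(r^2)$. Hence \eqref{Evb}, $D^*b=0$, \eqref{Ders} and Step~\ref{Step1} give $|\mathsf g|\le CV|v|+Ch$ and $|\mathsf e|\le Ch$.

Let the subscript $s$ denote the covariant derivative along $r\partial_r$, and let $\Delta_S$ be the covariant Laplacian of $\Sp^3$, acting on Cartesian components. Using $\Delta_0(x\cdot b)=x\cdot\Delta_0b+2\dv_0b$, we find
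\begin{equation}\label{Sys}
\left\{\begin{aligned}
&r^2\partial_tv=v_{ss}-4v_s+3v+\Delta_Sv+\mathsf g,\\
&r^2\partial_tp=p_{ss}-2p_s+\Delta_Sp+\mathsf g\cdot\nu-2\mathsf e,\\
&p_s+\dv q=\mathsf e,
\end{aligned}\right.
\end{equation}
where $\dv$ is the covariant divergence on $\Sp^3$.

Let $\theta=\theta_0^3$, where $\theta_0(t)$ increases from $0$ at $t=3\ell$ to $1$ at $t=4\ell$, equals $1$ afterwards, and satisfies $\theta_0'\le C/\ell$. For fixed $s$, let $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ refer to $L^2(\Sp^3\times[3\ell,6\ell],\theta\,d\nu\,dt)$. We define
$$Y(s):=\|v\|^2+30\|p\|^2\quad\text{and}\quad\cR:=V\|v\|^2+\|v\|\|h\|+\|h\|^2.$$
By Fubini's theorem, \eqref{Ratio} and \eqref{Smooth},
\begin{equation}\label{hH}
\|h\|^2\le C\big(\ell\omega^2+r^6\delta_*\big)\le Cz^{1/2}\Psi,\qquad Y_0:=\int_{3\ell}^{6\ell}\int_{\Sp^3}|v|^2\le Cr^2\delta_*.
\end{equation}
Integrating by parts in time and using H\"older's and Young's inequalities, we get
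\begin{equation}\label{Time}
r^2\big(\ip{v}{\partial_tv}+30\ip{p}{\partial_tp}\big)\ge-Cz^2Y^{2/3}Y_0^{1/3}\ge-CzY-C\delta_*\ell z^6.
\end{equation}

We need two inequalities on the sphere. In them, $\nabla p$ and $\nabla q$ are intrinsic covariant derivatives, and $\nabla_Sv$ is the spherical derivative of the Cartesian components. First, expanding $\nabla_Sv$ and integrating by parts gives
$$\|\nabla_Sv\|^2=\|\nabla p\|^2+3\|p\|^2+\|\nabla q\|^2+\|q\|^2+4\ip{p}{\dv q}.$$
The Ricci curvature of $\Sp^3$ is $2$, and the curvature of the restricted connection is at most $CV$. Therefore
$$-\|\nabla q\|^2\le\ip{\nabla_iq_j}{\nabla_jq_i}\le\|\dv q\|^2-(2-CV)\|q\|^2.$$
Together with the last equation in \eqref{Sys}, this gives
\begin{equation}\label{Sph1}
\|\nabla_Sv\|^2-3\|v\|^2\ge-2\|p_s\|^2-4\ip{p}{p_s}-C\cR.
\end{equation}
Second, a connection on $\Sp^3$ whose curvature is sufficiently small in $L^\infty$ has a gauge in which its $L^\infty$ norm is at most a constant times that of its curvature (Uhlenbeck \cite[Theorem~2.5]{U}). At each time, let $\bar p$ be the mean of $p$ in such a gauge. The first positive eigenvalue of $\Sp^3$ is $3$, so
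$$\|p-\bar p\|\le\tfrac1{\sqrt3}\|\nabla p\|+CV\|p\|\quad\text{and}\quad|\ip{\bar p}{\dv q}|\le CV\|v\|^2.$$
Since $p_s=\mathsf e-\dv q$ and $\frac1{2\sqrt3}<\frac13$, it follows that
\begin{equation}\label{Sph2}
|\ip{p}{p_s}|\le\tfrac13\big(\|\nabla p\|^2+\|p_s\|^2\big)+C\cR.
\end{equation}

We now pair the first two equations in \eqref{Sys} with $v$ and $30p$. Let $\cR':=\cR+zY+\delta_*\ell z^6$. By \eqref{Time}--\eqref{Sph2},
\begin{align*}
\tfrac12Y''-2Y'&\ge\|v_s\|^2+28\|p_s\|^2+30\|\nabla p\|^2-64\ip{p}{p_s}-C\cR'\\
&\ge\tfrac29\big(\|v_s\|^2+30\|p_s\|^2\big)-C\cR'\ge\frac{(Y')^2}{18Y}-C\cR'
\end{align*}
wherever $Y>0$. Where $Y>\Psi$, \eqref{Ratio} and \eqref{hH} give $\cR'\le C(V+z^{1/4})Y$. At such points, the function $U:=e^{-2s}Y^{8/9}$ therefore satisfies
$$U''\ge(4-\Theta)U,\qquad\Theta:=C\big(V+z^{1/4}\big).$$
By \eqref{V1}, we have $\int\Theta\,ds\le1/2$ if $\eps$, $c_0$ and $c_1$ are small. We apply Lemma~\ref{Lem3} with $\kappa=2$ and
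$$\psi:=C_2\,e^{-2s}\delta_*^{8/9}\big(\mu^{16/9}+\ell^{8/9}z^4\big)\ge e^{-2s}\Psi^{8/9},$$
where $C_2\ge1$ is so large that $U\le\psi$ at $r=4\mu$ and $r=c_1\sqrt\ell$. This is possible by \eqref{hH}. At an interior maximum point of $U/\tilde\psi$ with value larger than $1$, we would have $4-\Theta\le U''/U\le4-2\Theta$, which is absurd. Hence $U\le2\psi$, that is, $Y\le C\Psi$. This proves \eqref{Step2Eq}, and \eqref{Sharpb} follows because $\Psi\le\delta_*(\mu^2+r^4/\ell)$.

\begin{step}\label{Step3}
The estimate \eqref{SharpF} holds.
\end{step}

\noindent\emph{Proof of Step~\ref{Step3}.}
We work in the region $8\mu\le r\le r_1:=c_1\sqrt\ell/2$, with the metric $g$. Let $\beta(r,t)$ be the maximum of $r^3|b|+r^4|\nabla b|$ on the geodesic sphere of radius $r$. By \eqref{Ratio}, \eqref{Smooth} and \eqref{Step2Eq}, on each dyadic interval of radii in this region,
\begin{equation}\label{Beta}
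\int_I\sup_{\rho\le r\le2\rho}\beta(r,t)^2\,dt\le C\Psi(\rho).
\end{equation}
Fix $t\in I$, and set $s_*:=\log\sigma$ and $V_1:=c_2(e^{-|s-s_*|/8}+z^{1/8})$, where $c_2$ is a small constant. Let
$$\psi:=\sqrt{k(t)}\,\big(e^{s-s_*}+e^{s_*-s}\big),\qquad k(t):=\frac{64\mu^2}{\sigma^2}+\frac{\sigma^2}{r_1^2}V(r_1)+\sup_s\frac{e^{-2|s-s_*|}\beta}{V_1}.$$
Then $\psi^2\ge\beta/V_1$ everywhere, and $\psi^2\ge V\ge r^2|F|$ at $r=8\mu$ and $r=r_1$. Let $\tilde\psi$ be given by Lemma~\ref{Lem3} with $\kappa=1$ and $\Theta:=C_3(V+V_1)$. The constant $C_3$ is chosen below, independently of $\eps$, $c_0$ and $c_2$, and these are then taken so small that $\int\Theta\,ds\le1/2$.

We claim that $u:=|F|^{1/2}$ satisfies $ru\le\tilde\psi$. If not, $ru/\tilde\psi$ has an interior maximum larger than $1$. At the maximum point, $\nabla u$ is radial, $|\nabla u|\le2u/r$, $\beta\le V_1r^2|F|$ and
\begin{equation}\label{Touch}
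r^2\Delta u\le\big(-2\Theta+Cr^2\big)u.
\end{equation}
Take an orthonormal frame with $e_0=\nabla r$, and let $i,j\in\{1,2,3\}$. The Bianchi identity and the definition of $b$ give
$$\nabla_0F_{ij}=\nabla_iF_{0j}-\nabla_jF_{0i}\quad\text{and}\quad\nabla_0F_{0i}=-\sum_{j\ne i}\nabla_jF_{ji}-b_i.$$
The twelve tangential derivatives that appear here are distinct components of $\nabla F$. Hence $|\nabla_0F|\le\sqrt2\,(\sum_i|\nabla_iF|^2)^{1/2}+|b|$. Since $|\nabla|F||\le|\nabla_0F|$ at our point, we obtain the refined Kato inequality
$$|\nabla F|^2\ge\tfrac32\big|\nabla|F|\big|^2-|b|\big|\nabla|F|\big|.$$
On the other hand, the Weitzenb\"ock formula gives
$$2u^3\Delta u+\tfrac32\big|\nabla|F|\big|^2=\tfrac12\Delta|F|^2\ge|\nabla F|^2-|F||Db|-C|F|^3-C|F|^2.$$
It follows that
$$r^2\Delta u\ge-C\Big(V+\frac{\beta}{r^2|F|}\Big)u\ge-C(V+V_1)u.$$
This contradicts \eqref{Touch} if $C_3$ is large, and the claim is proved.

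The claim gives $f(\sigma,t)\le Ck(t)^2$. We have $V(r_1)^2\le C((\mu^2/\ell)^{5/4}+\delta_*)$. Moreover, by \eqref{Beta} and the inequality $e^{-4|s-s_*|}z^4\le\sigma^4/\ell^2$,
$$\int_I\sup_s\frac{e^{-4|s-s_*|}\beta^2}{V_1^2}\,dt\le C\delta_*\sum\Big(\mu^2e^{-\frac{15}{4}|s-s_*|}+\frac{\sigma^4}{\ell}z^{1/4}\Big)\le C\delta_*\Big(\mu^2+\frac{\sigma^4}{\ell}\Big),$$
where the sum is over dyadic radii. Integrating $k(t)^2$ over $I$ now yields \eqref{SharpF}, which completes the proof of Lemma~\ref{Lem4}.
\end{proof}

The constants $\eps$, $c_0$ and $c_1$ are now fixed.

\begin{proof}[Proof of Proposition~\ref{Pr}]
Let $\Lambda:=KL\le L^2$ and $\hat t:=\min(t-t_0,t_1-t)$. We define
$$\rho(t)^2:=K\mu^2+\min\Big(\hat t,\mu\sqrt{\Lambda\hat t}\Big)\quad\text{and}\quad\chi:=r^2\zeta\big(r/\rho(t)\big).$$
The function $\rho^2$ is $1$-Lipschitz, $\mu\le\rho\le R/2$, and $\int\chi|F|^2=Q$ at $t_0$ and $t_1$. Since $S$ is trace-free and $\nabla^2r^2=2g+O(r^2)$, the identity \eqref{Id2} gives $|Q(t_1)-Q(t_0)|\le C\int_{I_0}Z\,dt$, where
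$$Z(t):=f(\rho,t)+\int_{B_{2\rho}}\big(r^2|b|^2+r^2|J|^2+r^2|F|^2+r|F||J|\big).$$
Let $C_1$ be a large constant, to be fixed below.

We first consider the times where $\hat t\le C_1\Lambda\mu^2$. There, $c(K\mu^2+\hat t\,)\le\rho^2\le C\Lambda\mu^2$. By Lemma~\ref{Lem2}, the integral of $f(\rho,t)$ over these times is at most
$$C\mu^2K^{-1/4}+C\Lambda\mu^2\big(\Lambda\mu^2/R^2\big)^{5/4}+C\Lambda\mu^2\delta(I_0).$$
The terms $r^2|b|^2$ and $r^2|J|^2$ contribute at most $C\Lambda\mu^2\delta(I_0)$. The last two terms contribute at most $C\Lambda^2\mu^4$, by \eqref{Energy}, \eqref{Morrey} and $r|F||J|\le r^2|F|^2+|J|^2$. Since $\mu=e^{-L}$ and $R^{-10}\le L$, the total is at most $C\mu^2(K^{-1/4}+\Lambda\delta(I_0))$.

We now consider the other times. For $j\ge0$, let $\ell:=2^jC_1\Lambda\mu^2/10$. We cover the set $\{10\ell\le\hat t\le20\ell\}$ by a bounded number of intervals $I=[t_*-\ell,t_*]$ with $t_*$ in this set. Altogether, there are at most $CL$ intervals. The enlarged intervals $I^*$ lie in $I_0$ and have bounded overlap. On $I$, the quantity $\rho^4$ is comparable to $\Lambda\mu^2\ell$. We fix $C_1$ so large that Lemma~\ref{Lem4} applies on $I$ to all radii between $8\mu$ and $2\rho$.

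By \eqref{SharpF},
$$\int_If(\rho,t)\,dt\le C\mu^2\big(\Lambda^{-1}+\Lambda\delta_*+\Lambda(\mu^2/\ell)^{5/4}\big).$$
Summing \eqref{Sharpb} over at most $CL$ dyadic radii, and using \eqref{Energy} in $B_{8\mu}$ and \eqref{Morrey} for $J$, we obtain
$$\int_I\int_{B_{2\rho}}r^2\big(|b|^2+|J|^2\big)\le C\Lambda\mu^2\delta_*.$$
For $8\mu\le\sigma\le2\rho$, \eqref{Morrey} and \eqref{SharpF} give
$$\int_I\int_{\cA(\sigma)}\big(r^2|F|^2+r|F||J|\big)\le C\sigma^2\sqrt\ell\,\Big(\int_If(\sigma,t)\,dt\Big)^{1/2}\le C\big(\ell\mu^2+\sigma^2\mu\sqrt\ell+\sigma^4\big).$$
The same integral over $I\times B_{8\mu}$ is at most $C\ell\mu^2$. Summing over dyadic radii bounds these two terms by $C\Lambda\mu^2\ell\le C\Lambda\mu^2\delta_*$. Finally, summing over all intervals $I$ gives
$$C\mu^2\big(L\Lambda^{-1}+\Lambda\delta(I_0)+\Lambda^{-1/4}\big)\le C\mu^2\big(K^{-1/4}+KL\,\delta(I_0)\big),$$
and Proposition~\ref{Pr} follows.
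\end{proof}

\section{Proofs of Theorems~\ref{Th1} and~\ref{Th2} and Corollaries~\ref{Cor1} and~\ref{Cor2}}\label{Sec4}

Given $x_0\in M$ and $R\le r_0$, we define the outermost scale of concentration by
$$\lambda(t):=\max\{\sigma\in(0,R]:\,f(\sigma,t)\ge\eps\},$$
and we set $\lambda(t):=0$ if there is no such $\sigma$. The function $\lambda$ is upper semicontinuous. If $\lambda(t)\le\mu<R$, then $f(\sigma,t)\le\eps$ for all $\sigma\in[\mu,R]$. We first show that this scale cannot decrease quickly.

\begin{lemma}\label{Lem5}
There is $\eta>0$ such that the following holds if $r_0$ is small. Assume that $\cD([0,t_1])\le\eta$, and that $t_0\le t_1$ and $\mu:=\lambda(t_0)$ satisfy
$$\mu=\max_{[t_0,t_1]}\lambda,\qquad0<\mu\le\exp(-R^{-10}),\qquad\mu^2\le t_0.$$
Then $\lambda(t_1)>0$ and $\log(1/\lambda(t_1))\le e^{C(1+t_1)}\log(1/\mu)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lem5}]
Let $L:=\log(1/\mu)$. We claim that there are constants $K\ge4$ and $c_*\le c_0$ such that
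\begin{equation}\label{Claim}
\delta([t_0,t_1])\le c_*/L\quad\Longrightarrow\quad\lambda(t_1)\ge\mu/K.
\end{equation}
Let $Q$ be as in \eqref{DefQ}. Since $f(\mu,t_0)\ge\eps$, we have $Q(t_0)\ge\eps\mu^2$. Proposition~\ref{Pr} then gives
\begin{equation}\label{Low}
Q(t_1)\ge\big(\eps-CK^{-1/4}-CKc_*\big)\mu^2.
\end{equation}
Assume that $\lambda(t_1)<\mu/K$, and let $I:=[t_1-\mu^2,t_1]$. If $r_0$ is small, then $\delta(I)\le2\eta$, so there is $t_*\in I$ with $\mu^2\|b(t_*)\|_{L^2}^2\le C\eta$. For $\sigma\in[2\mu/K,R/2]$, we apply \eqref{Own} to a cutoff function equal to $1$ on $\cA(\sigma)$ and supported in $\{\sigma/2\le r\le4\sigma\}$. We obtain $f(\sigma,t_*)\le3\eps+CK\sqrt\eta$. Hence $[2\mu/K,R/2]$ is a neck at time $t_*$ if $K\sqrt\eta$ is small. Summing the estimate of Lemma~\ref{Lem2} over dyadic radii, and using \eqref{Energy} in $B_{2\mu/K}$, we get
$$Q(t_*)\le C\mu^2\big(K^{-2}+K^{9/4}(\mu/R)^{5/2}+K^2\eta\big).$$
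By \eqref{Own} again, $Q(t_1)\le Q(t_*)+CK\mu^2\sqrt\eta$. We choose $K$ large, then $c_*$ and $\eta$ small, and finally $r_0$ small, which also ensures $K\le L$. Then $Q(t_1)<\eps\mu^2/2$, whereas \eqref{Low} gives $Q(t_1)\ge\eps\mu^2/2$. This proves \eqref{Claim}.

We now iterate, starting from $s_0:=t_0$. Assume that $s_i$ is a maximum point of $\lambda$ on $[s_i,t_1]$ and that $L_i:=\log(1/\lambda(s_i))$ satisfies $L\le L_i\le L+i\log K$. If $\delta([s_i,t_1])\le c_*/L_i$, we stop, and \eqref{Claim} gives $\lambda(t_1)\ge\lambda(s_i)/K$. Otherwise, let $t'<t_1$ be such that $\delta([s_i,t'])=c_*/L_i$, and let $s_{i+1}$ be a maximum point of $\lambda$ on $[t',t_1]$. By \eqref{Claim} on $[s_i,t']$, we have $L_{i+1}\le L_i+\log K$. If the process reaches the index $i$, then
$$t_1+\eta\ge\sum_{j=0}^{i-1}\frac{c_*}{L+j\log K}\ge\frac{c_*}{\log K}\log\frac{L+i\log K}{L}.$$
So the process stops, at an index with $L+i\log K\le Le^{C(t_1+\eta)}$. The lemma follows.
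\end{proof}

We then pass from one level of a bubble tree to the next. For $\tau<T$, let
$$X:=1+\tau+\|F(0)\|_{L^\infty}\quad\text{and}\quad\cM(\sigma):=\sup_{y\in M,\ t\le\tau}\int_{B(y,\sigma)}|F(t)|^2.$$

\begin{lemma}\label{Lem6}
The following holds if $\eta$ and $r_0$ are small. Assume that $\cD([0,\tau])\le\eta$, $R\le r_0/X$ and $\cM(2R)\le e$, where $e\ge\eps$. Then
$$\cM(\nu)\le e-\eps/4,\quad\text{where }\nu:=\exp\big(-\exp(R^{-2})\big).$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lem6}]
If not, there are $x_0\in M$ and $t_1\le\tau$ such that $\int_{B_\nu}|F(t_1)|^2>e-\eps/4$. The energy in $B_{2R}\setminus B_\nu$ at time $t_1$ is then less than $\eps/4$, so $\lambda(t_1)<\nu$. Let $\rho:=\frac12\exp(-R^{-10})$, so that $\nu<\rho^3$. Let $t_0$ be the last time in $[0,t_1]$ at which $\lambda\ge\rho^3$, and let $t_0:=0$ if there is no such time. Then $[\rho^3,R]$ is a neck at all times in $(t_0,t_1]$.

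We apply \eqref{Id2} with $\chi=\zeta(r/\rho)$. Together with Lemma~\ref{Lem2}, it gives, for $t\in(t_0,t_1]$,
\begin{align*}
\frac{d}{dt}\int_M\chi|F|^2&\le C\rho^{-2}f(\rho,t)+C\int_{B_{2\rho}}|J|^2\\
&\le C\rho^{1/2}R^{-5/2}+C\int_M|a|^2+C\int_{B_{\sqrt\rho}}|J|^2+C\rho^{1/4}\int_M|J|^2.
\end{align*}
By \eqref{Energy} and \eqref{Morrey}, the integral of the right-hand side over $[t_0,t_1]$ is at most $C\eta+C\rho^{1/4}R^{-5/2}X$. Since $X\le1/R$, this is less than $\eps/4$ when $\eta$ and $r_0$ are small. Hence
\begin{equation}\label{Back}
\int_{B_{2\rho}}|F(t_0)|^2>e-\frac\eps2\ge\frac\eps2.
\end{equation}
Since $\rho^4X^2$ is small, \eqref{Short} and \eqref{Back} imply $t_0>c/X\ge4\rho^2$. In particular $t_0>0$, so $\lambda(t_0)\ge\rho^3$ and $\lambda(t_0)=\max_{[t_0,t_1]}\lambda$. Moreover, \eqref{Back} and $\cM(2R)\le e$ give $\lambda(t_0)<2\rho$. Lemma~\ref{Lem5} therefore applies and yields
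$$\log\frac1{\lambda(t_1)}\le3e^{C/R}\log\frac1\rho<\exp(R^{-2})$$
when $r_0$ is small. This contradicts $\lambda(t_1)<\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th2}]
Assume first that $\cD([0,\tau])\le\eta$. We define
$$R_0:=r_0/X\quad\text{and}\quad R_{j+1}:=\tfrac12\exp\big(-\exp(R_j^{-2})\big),$$
so that $1/R_{j+1}\le\exp_3(1/R_j)$. By \eqref{Energy}, $\cM(2R_0)\le C$. By Lemma~\ref{Lem6}, there is an index $j\le C/\eps$ such that $\cM(2R_j)\le\eps$. Lemma~\ref{Lem1} then gives $\|F(t)\|_{L^\infty}\le CR_j^{-2}$ for $4R_j^2\le t\le\tau$, and \eqref{Short} covers the earlier times. Hence there is an integer $N_1$, depending only on $m$, $\cE_0$ and the fixed data, such that
\begin{equation}\label{Piece}
\|F(\tau)\|_{L^\infty}\le\exp_{N_1}\big(\tau+\|F(0)\|_{L^\infty}\big).
\end{equation}
In general, \eqref{Energy} allows us to divide $[0,t]$ into at most $1+C/\eta$ intervals on each of which $\cD\le\eta$. The energy is nonincreasing, so \eqref{Piece} applies on each interval with the same $N_1$. Since $t+\exp_n(y)\le\exp_{n+1}(y)$ for $y\ge t$, we obtain \eqref{Tower} with $N\le(N_1+1)(1+C/\eta)$.

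If $T<\infty$, then $F$ is bounded on $[0,T)$. By Lemma~\ref{Lem1} with a fixed small radius, all covariant derivatives of $F$ and $\phi$, and thus of $\partial_tA$ and $\partial_t\phi$, are bounded near $T$. So $(A,\phi)$ converges smoothly as $t\to T$. Smooth initial data admit smooth solutions for a short time, by the usual gauge-fixing argument (see \cite[Section~6.3.1]{DK} and \cite{St,FH}). Namely, adding the infinitesimal gauge transformation generated by $D_A^*(A-A_0)$ makes \eqref{Flow} strictly parabolic, and this transformation is then removed by solving an ordinary differential equation. Restarting the flow at time $T$ gives the required extension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th1}]
Let $(A,\phi)$ be a smooth solution with initial datum $(A_0,\phi_0)$ on a maximal interval $[0,T)$. By \eqref{HypW}, \eqref{EvPhi} and the maximum principle,
$$1+|\phi|^2\le e^{2C_Wt}\big(1+\|\phi_0\|_{L^\infty}^2\big),$$
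where we may assume that $C_W\ge0$. If $T$ were finite, $\phi$ would be bounded, and Theorem~\ref{Th2} would extend the solution beyond $T$. Hence $T=\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor1}]
Assume that $\ip{W'(\phi)}{\phi}\ge0$ for $|\phi|\ge m_0$. Then \eqref{HypW} holds, and \eqref{EvPhi} gives $|\phi|\le\max(m_0,\|\phi_0\|_{L^\infty})$ at all times. It remains to apply Theorems~\ref{Th1} and~\ref{Th2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor2}]
An invariant connection has the form $A+\sum_\alpha\phi_\alpha\,dy^\alpha$, where $A$ is a connection on $P$ and $\phi=(\phi_1,\dots,\phi_k)$ consists of sections of the adjoint bundle. Its Yang--Mills energy is $\cE(A,\phi)$ with
$$W(\phi)=\frac12\sum_{\alpha<\beta}\big|[\phi_\alpha,\phi_\beta]\big|^2.$$
The gradient of the Yang--Mills energy at an invariant connection is invariant, so the Yang--Mills flow reduces to \eqref{Flow}. Since $\ip{W'(\phi)}{\phi}=4W(\phi)\ge0$, Theorem~\ref{Th1} applies.
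\end{proof}

\end{document}
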